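\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{notn}[thm]{Notation}
\def\G{\mathrm{G}} \def\H{\mathrm{H}} \def\T{\mathrm{T}} \def\M{\mathrm{M}}
\def\g{\mathfrak{g}} \def\h{\mathfrak{h}} \def\t{\mathfrak{t}}
\def\q{\mathfrak{q}} \def\m{\mathfrak{m}} \def\e{\mathfrak{e}}
\def\K{\mathfrak{K}} \def\treg{\t_{\mathrm{reg}}}
\def\II{\mathcal{I}} \def\SI{\mathcal{SI}} \def\FF{\mathcal{F}}
\def\EE{\mathcal{E}} \def\CC{\mathbb{C}} \def\QQ{\mathbb{Q}}
\def\GL{\mathrm{GL}} \def\SO{\mathrm{SO}} \def\Sp{\mathrm{Sp}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\ad}{ad}
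\DeclareMathOperator{\meas}{meas} \DeclareMathOperator{\rk}{rk}

\begin{document}
\title{On Kostant Sections, Fourier Transforms, and Matching Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier transform and the locally constant functions on the adjoint quotient both act on the space of orbital integrals on a reductive $p$-adic Lie algebra. We prove that the resulting module has finite length. For quasi-split classical groups and every $p$, we show that its submodules are exactly the intersections of kernels of endoscopic transfers. It follows that these two operations produce every pair of matching functions from one pair attached to a Kostant section. For split exceptional groups we construct additional symmetries, which show that the last two statements fail.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\QQ_p$, and let $\g$ be the Lie algebra of a connected reductive $F$-group $\G$. Write $\II(\g)$ for the quotient of $C_c^\infty(\g(F))$ by the functions whose regular semisimple orbital integrals vanish. Two operations on $\II(\g)$ are known to respect endoscopic transfer. For multiplication by a locally constant function on the adjoint quotient, this is obvious. For the Fourier transform, it is a theorem of J.-L. Waldspurger \cite{Wal97}, which rests on the fundamental lemma \cite{Ngo10,Wal06}.

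These operations are a principal source of explicit matching functions. D. Kazhdan and Y. Varshavsky used them to transfer Deligne--Lusztig functions \cite{KV12}. For $\G$ quasi-split, J. Adler, J. Fintzen and S. Varma \cite{AFV18} considered the characteristic function $\phi$ of a Moy--Prasad coset $Y+\g_{x,0+}$, with $Y$ regular nilpotent. Under mild hypotheses on $p$, they used a Kostant section to show that $\phi$ matches a multiple of its analogue $\phi_\H$ on an endoscopic Lie algebra. They then obtained further pairs by scaling and Fourier transformation. One would like to know how much of the transfer can be reached in this way.

We answer this by studying the subspaces of $\II(\g)$ preserved by the two operations, which we call \emph{submodules}. Our first result (Theorem \ref{constant}) holds for every $\G$:
\begin{enumerate}[(a)]
\item Each submodule is cut out by linear relations among the orbital integrals within a stable conjugacy class, with coefficients that are constant along each Cartan subalgebra. In particular, $\II(\g)$ has finite length.
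\end{enumerate}
Our second result (Theorem \ref{main}, Corollaries \ref{lattice} and \ref{generation}) determines the possible relations. Suppose that $\G$ is a quasi-split general linear, unitary, special orthogonal or symplectic group, or a central quotient of one. Then:
\begin{enumerate}[(a)]
\addtocounter{enumi}{1}
\item The submodules of $\II(\g)$ are precisely the intersections of kernels of endoscopic transfers. The composition factors are pairwise nonisomorphic. They are indexed by the endoscopic data, elliptic or not, up to a natural equivalence.
\item The function $\phi$ generates $\II(\g)$. Hence, up to functions with vanishing (stable) orbital integrals, \emph{every} matching pair is a linear combination of pairs obtained from $\phi$ and its transfer by the two operations. If $\G$ is adjoint and unramified, one may start instead with the pair of the fundamental lemma.
\end{enumerate}
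The definition of a submodule involves neither a dual group nor a transfer factor. Thus (b) says that, for classical groups, Fourier analysis on $\g(F)$ detects endoscopy and nothing else. An analogue of (b) and (c) for stable orbital integrals holds for all quasi-split groups (Corollary \ref{stable}).

The third result explains the restriction to classical groups. The rational classes in a regular stable class form a finite abelian group, once the class that meets the Kostant section is taken as the origin. We show that the invertible power maps of these groups preserve $\II(\g)$ and commute with the Fourier transform (Proposition \ref{adams}). It follows that a split adjoint simple group satisfies (b), or (c), if and only if it is of classical type.

The existence of the submodules in (b) is due to Waldspurger. The corresponding subquotients are also known: one filters $\II(\g)$ by Levi subgroups and decomposes the cuspidal pieces by elliptic endoscopic data (see \cite{Art96} and \cite[\S4]{Wal14}). What is new is that, for classical groups, these subquotients are simple and there are no further submodules. The model for the question is archimedean. There, invariant differential operators play the role of our two operations, and the decompositions found by Hotta--Kashiwara \cite{HK84}, Wallach \cite{Wll93} and Levasseur--Stafford \cite{LeS97} are governed by representations of the Weyl group. We know of no earlier $p$-adic counterpart.

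The proofs run as follows. By stationary phase, one can move a function supported near a regular stable class to any other regular point of the same Cartan subalgebra. Stationary phase was used on these spaces in \cite[\S VIII]{Wal95} and \cite{KP01}; the point here is that all rational classes acquire the same factor. This gives (a). Next we let the point tend to zero. The Shalika germ of the zero orbit then shows that certain transfers vanish at the origin, and a Fourier transform spreads this vanishing to all Cartan subalgebras. At that step different endoscopic classes might cancel. They do not, because transfer factors equal $1$ on the Kostant section, by a theorem of R. Kottwitz \cite{Kot99}.

\textbf{Remarks on the hypotheses.}
We place no condition on $p$ or on ramification. When the hypotheses of \cite{AFV18} fail, any sufficiently small compact open neighborhood of $Y$ can replace $Y+\g_{x,0+}$ in (c). Statement (a) uses no endoscopy. The later results use the transfer theorem, and do not give a new proof of it. For a general quasi-split group we classify only the submodules that we call diagonal. We do not determine the others.

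\textbf{Structure of the paper.}
After recalling results of Harish-Chandra and Weil, we carry out the stationary phase computation in \S\ref{computation} and prove (a) in \S\ref{relations}. In \S\ref{transfer} and \S\ref{types} we review transfer and order the endoscopic data. The only property of classical groups that we need is isolated in \S\ref{separation}. We prove (b) in \S\ref{main result} and (c) in \S\ref{all pairs}. The power maps are treated in \S\ref{power}.

\section{Submodules of the space of orbital integrals}

\subsection{Basic notation}
Let $\Gamma=\mathrm{Gal}(\overline F/F)$, let $\varpi$ be a uniformizer of $F$, and let $|\cdot|$ be the normalized absolute value, extended to $\overline F$. Fix a nontrivial character $\psi$ of $F$ and a nondegenerate $\G$-invariant symmetric bilinear form $\langle\cdot,\cdot\rangle$ on $\g$. Every nondegenerate subspace of $\g(F)$ gets its self-dual measure. For a lattice $L$ in such a subspace, $L^*$ denotes the dual lattice there with respect to $\psi(\langle\cdot,\cdot\rangle)$. The group $\G(F)$ and its maximal tori get the corresponding Haar measures. Put
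\[
\FF f(Z)=\int_{\g(F)}f(X)\psi(\langle X,Z\rangle)\,dX,
\]
so that $\FF^4=1$. For $X$ regular semisimple with centralizer $\T$, put $D_\g(X)=|\det(\ad X;\g/\t)|$ and
\[
I(X,f)=D_\g(X)^{1/2}\int_{\G(F)/\T(F)}f(\Ad g(X))\,dg.
\]
This is a locally constant function of $X$. Let $\chi:\g\to\q$ be the adjoint quotient. For a locally constant function $a$ on $\q(F)$, we write $af$ for $(a\circ\chi)f$.

All maximal tori are defined over $F$. They fall into finitely many $\G(F)$-conjugacy classes. For such a torus $\T$, let $\treg$ be the set of regular elements of $\t(F)$. Let $J_\T$ be a set of representatives for the $\G(F)$-conjugacy classes of $F$-embeddings $j:\T\to\G$ that are $\G(\overline F)$-conjugate to the inclusion. This set is finite. For $X\in\treg$, the elements $jX$ represent the distinct $\G(F)$-orbits in the stable class of $X$.

Throughout, $E$ is a finite-dimensional complex vector space. We regard elements of $\II(\g)\otimes E$ as classes of $E$-valued functions.

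\begin{notn}
For $f\in\II(\g)\otimes E$ and $X\in\treg$, write $f[X]=(I(jX,f))_{j}\in E^{J_\T}$.
\end{notn}

\begin{remark}\label{local}
The map $\chi:\treg\to\q(F)$ is a local homeomorphism. If it is injective on a compact open set $\omega$, then every locally constant function on $\omega$ has the form $a\circ\chi$, with $a$ supported in $\chi(\omega)$. Moreover, the orbits of the $jX$ are disjoint and closed. So, given $v\in E^{J_\T}$ and a small enough compact open neighborhood $\omega$ of $X$, there is an $f$ supported over $\chi(\omega)$ with $f[X']=v$ for all $X'\in\omega$.
\end{remark}

\subsection{Some results of Harish-Chandra}
We use the following two facts \cite[Theorems 3.1 and 4.4]{HC99}.
\begin{enumerate}
\item[(H1)] A function whose regular semisimple orbital integrals vanish is annihilated by every invariant distribution.
\item[(H2)] If an invariant distribution is supported in $\Ad\G(F)(\Omega)$ for some compact set $\Omega$, then its Fourier transform is a locally integrable function.
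\end{enumerate}
By (H1), the linear forms on $\II(\g)$ are the invariant distributions, and $\FF$ acts on $\II(\g)$.

Statement (H2) applies to distributions supported in $\chi^{-1}(C)$ with $C$ compact. Indeed, each map $\t(F)\to\q(F)$ is proper, so the semisimple elements of $\chi^{-1}(C)$ can all be conjugated into one compact open set $\Omega$. The same then holds for every element of $\chi^{-1}(C)$, since its semisimple part lies in the closure of its orbit.

\begin{df}
A \emph{submodule} of $\II(\g)\otimes E$ is a subspace $V$ stable under $\FF$ and under $f\mapsto af$ for all locally constant $a:\q(F)\to\CC$. For $X\in\treg$, we put $V_X=\{f[X]\mid f\in V\}$.
\end{df}

\subsection{Comments on Weil indices}
Let $Q$ be a nondegenerate quadratic form on a nondegenerate subspace of $\g(F)$, and compute $\det Q$ relative to $\langle\cdot,\cdot\rangle$. By \cite{Wei64}, there is a root of unity $\gamma(Q)$ such that, for all sufficiently large lattices $L$,
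\begin{equation}\label{weil}
\int_L\psi(Q(N)/2)\,dN=\gamma(Q)\,|\det Q|^{-1/2}.
\end{equation}
The index $\gamma$ is multiplicative in orthogonal sums and trivial on hyperbolic forms. If $Q$ is a multiple of the norm form of a quadratic extension with associated character $\varepsilon$, then $\gamma(bQ)=\varepsilon(b)\gamma(Q)$.

A root $\alpha$ of $\T$ is \emph{symmetric} if $-\alpha\in\Gamma\alpha$. In that case its field of definition $F_\alpha$ is quadratic over the field of definition $F_{\pm\alpha}$ of $\{\pm\alpha\}$. Let $\varepsilon_\alpha$ be the associated character of $F_{\pm\alpha}^\times$. We write $\alpha$ also for $d\alpha$.

For $X,Z\in\treg$ and $j\in J_\T$, consider the form
\[
Q^j_{X,Z}(N)=\langle[N,jX],[N,jZ]\rangle
\]
on the orthogonal complement of $j\t(F)$. It satisfies $|\det Q^j_{X,Z}|=D_\g(X)D_\g(Z)$.

\begin{lm}\label{index}
For $X,X',Z\in\treg$, the ratio $\gamma(Q^j_{X',Z})/\gamma(Q^j_{X,Z})$ does not depend on $j$.
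\end{lm}
\begin{proof}
Identify the roots of $j\T$ with those of $\T$; this respects $\Gamma$. The form $Q^j_{X,Z}$ is an orthogonal sum indexed by the orbits of $\Gamma\times\{\pm1\}$ on the roots. The summand of a nonsymmetric root is hyperbolic.

For $\alpha$ symmetric, choose a root vector $e\in\g(F_\alpha)$ for $j\T$, and denote conjugation over $F_{\pm\alpha}$ by a bar. The map $z\mapsto\mathrm{tr}_{F_\alpha/F}(ze)$ identifies $F_\alpha$ with the summand of $\alpha$, on which the form becomes
\[
z\mapsto \mathrm{tr}_{F_{\pm\alpha}/F}\bigl(-2\langle e,\bar e\rangle\,\alpha(X)\alpha(Z)\,z\bar z\bigr).
\]
Its index is that of a multiple of a norm form over $F_{\pm\alpha}$, for the character $\psi\circ\mathrm{tr}$. So the ratio equals $\prod\varepsilon_\alpha(\alpha(X')/\alpha(X))$, the product running over the $\Gamma$-orbits of symmetric roots.
\end{proof}

\subsection{An orbital integral computation}\label{computation}
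Fix $Z\in\treg$ and a lattice $\Lambda\subset\t(F)$. Put $\Lambda_n=\varpi^{4n}\Lambda$ and $Z_n=\varpi^{-10n}Z$. Since $Z_n+\Lambda_n^*=\varpi^{-10n}(Z+\varpi^{6n}\Lambda^*)$, for large $n$ this set lies in $\treg$ and $\chi$ is injective on it.

\begin{lm}\label{packet}
Let $X\in\treg$, and let $n$ be sufficiently large. For each $v=(v_j)\in E^{J_\T}$ there is a function $P=P_{X,v}$ such that:
\begin{enumerate}[(i)]
\item $P$ is supported over $\chi(X+\Lambda_n)$, and
\[
P[X+U]=\psi(-\langle U,Z_n\rangle)\,\bigl(\gamma(Q^j_{X,Z})v_j\bigr)_j\qquad(U\in\Lambda_n);
\]
\item $\FF P$ is supported over $\chi(Z_n+\Lambda_n^*)$, and
\[
(\FF P)[Z']=\meas(\Lambda_n)\,\psi(\langle X,Z'\rangle)\,v\qquad(Z'\in Z_n+\Lambda_n^*).
\]
\end{enumerate}
\end{lm}
\begin{proof}
By linearity we may assume that $E=\CC$ and that $v$ is the basis vector indexed by some $j$. Replacing $\T$ by $j\T$, we may assume that $j$ is the inclusion. Let $\m$ be the orthogonal complement of $\t(F)$.

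Let $X_0\in\treg$, and let $\Lambda_0\subset\t(F)$ and $M_0\subset\m$ be lattices. By the inverse function theorem, for large $k$ the map $(N,U)\mapsto\Ad(\exp N)(X_0+U)$ is a bijection
\[
\varpi^k(\ad X_0)^{-1}M_0\times\varpi^k\Lambda_0\longrightarrow X_0+\varpi^k(\Lambda_0\oplus M_0),
\]
where $\ad X_0$ is inverted on $\m$. Also, $\chi$ is injective on $X_0+\varpi^k\Lambda_0$. So a function $f$ supported in the target satisfies
\begin{equation}\label{chart}
I(X_0+U,f)=D_\g(X_0)^{1/2}\int_{\varpi^k(\ad X_0)^{-1}M_0}f\bigl(\Ad(\exp N)(X_0+U)\bigr)\,dN
\end{equation}
for $U\in\varpi^k\Lambda_0$, and it vanishes on all other orbits.

Now fix a lattice $M\subset\m$, put $L=\varpi^{4n}(\Lambda\oplus M)$, and define
\[
P(X')=D_\g(Z_n)^{1/2}\,\psi(-\langle X'-X,Z_n\rangle)\,\one_{X+L}(X').
\]
We apply \eqref{chart} with $X_0=X$ and $k=4n$. Both $N$ and $U$ are $O(\varpi^{4n})$, and $[N,X+U]$ is orthogonal to $Z_n$. Hence
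\[
\langle\Ad(\exp N)(X+U)-X,Z_n\rangle=\langle U,Z_n\rangle-\tfrac12Q^j_{X,Z}(\varpi^{-5n}N)+O(\varpi^{2n}).
\]
For large $n$ the error lies in $\ker\psi$, and $\varpi^{-5n}N$ runs over the large lattice $\varpi^{-n}(\ad X)^{-1}M$. By \eqref{weil}, the integral over $N$ of the quadratic character is $\gamma(Q^j_{X,Z})(D_\g(X)D_\g(Z_n))^{-1/2}$. This proves (i).

Next,
\[
\FF P(Z')=D_\g(Z_n)^{1/2}\meas(L)\,\psi(\langle X,Z'\rangle)\,\one_{Z_n+L^*}(Z').
\]
After a dilation by $\varpi^{10n}$, we may apply \eqref{chart} with $X_0=Z$ and $k=6n$. Now $N$ runs over $(\ad Z_n)^{-1}\varpi^{-4n}M^*$, which has measure $D_\g(Z_n)^{-1}\meas(\varpi^{4n}M)^{-1}$. For $Z'\in Z_n+\Lambda_n^*$ we have $\langle X,\Ad(\exp N)Z'-Z'\rangle=O(\varpi^{2n})$, so the integrand is constant. This proves (ii).
\end{proof}

\subsection{Relations with constant coefficients}\label{relations}

\begin{thm}\label{constant}
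Let $V\subset\II(\g)\otimes E$ be a submodule.
\begin{enumerate}[(i)]
\item For each maximal torus $\T$, the subspace $V_X\subset E^{J_\T}$ is independent of $X\in\treg$. Denote it by $V_\T$.
\item An element $f$ lies in $V$ if and only if $f[X]\in V_\T$ for all $\T$ and all $X\in\treg$.
\end{enumerate}
Consequently $\II(\g)$ has length at most $\sum_\T|J_\T|$, where $\T$ runs over the $\G(F)$-conjugacy classes of maximal tori.
\end{thm}
\begin{proof}
(i) Let $X,X'\in\treg$ and $f\in V$. Define $v$ by $f[X]=(\gamma(Q^j_{X,Z})v_j)_j$. Take $n$ so large that Lemma \ref{packet} applies to $X$ and $X'$, and that $f[\,\cdot\,]$ is constant on $X+\Lambda_n$. By Remark \ref{local} and Lemma \ref{packet}(i), we have $P_{X,v}=af$ in $\II(\g)\otimes E$ for a suitable $a$.

Choose $b$ with $b(\chi(Z'))=\psi(\langle X'-X,Z'\rangle)$ for $Z'\in Z_n+\Lambda_n^*$. Lemma \ref{packet}(ii) gives $\FF P_{X',v}=b\,\FF P_{X,v}$ in $\II(\g)\otimes E$. Hence $P_{X',v}\in V$. By Lemma \ref{index}, $P_{X',v}[X']$ is a nonzero scalar times $f[X]$. Thus $V_X\subset V_{X'}$, and (i) follows by symmetry.

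(ii) Suppose that $f[X]\in V_\T$ for all $\T$ and $X$. Let $\q_{\mathrm{rs}}\subset\q(F)$ be the set where the discriminant is nonzero. Over a neighborhood of any point of $\q_{\mathrm{rs}}$, the orbital integrals of $f$ agree with those of an element of $V$. So $af\in V$ for every $a\in C_c^\infty(\q_{\mathrm{rs}})$.

Let $\Theta$ be a linear form on $\II(\g)\otimes E$ that vanishes on $V$. We must show that $\Theta(f)=0$. Represent $f$ by a function, and choose $b\in C_c^\infty(\q(F))$ with $b\FF f=\FF f$. The linear form
\[
\Theta'(f')=\Theta(\FF^{-1}(b\,\FF f'))
\]
vanishes on $V$ and satisfies $\Theta'(f)=\Theta(f)$. By (H2), it is given by a locally integrable function. Let $a_1,a_2,\dots$ be the characteristic functions of an increasing sequence of compact open sets with union $\q_{\mathrm{rs}}$. Then $a_kf\to f$ almost everywhere, so dominated convergence gives $\Theta'(f)=\lim\Theta'(a_kf)=0$.

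Finally, (ii) shows that $\sum_\T\dim V_\T$ increases strictly with $V$.
\end{proof}

\section{Submodules and matching functions}
From now on $\G$ is quasi-split. Fix an $F$-pinning, the associated regular nilpotent element $Y$, and a Kostant section $Y+L_F$ as in \cite[\S2]{AFV18}. This section meets each regular semisimple stable class in exactly one point.

\subsection{Transfer and the Kostant section}\label{transfer}
The set $J_\T$ is identified with the image of $H^1(F,\T_{\mathrm{sc}})$ in $H^1(F,\T)$. This is a group, with character group
\[
\K(\T)=\widehat\T^\Gamma\big/\,\widehat\T^{\Gamma,0}Z(\widehat\G)^\Gamma
\]
(see \cite{Kot86}). For $X\in\treg$, let $j_X\in J_\T$ be the element for which the orbit of $j_XX$ meets $Y+L_F$. For $\kappa\in\K(\T)$, put
\[
I^\kappa(X,f)=\sum_{j\in J_\T}\kappa(j)I(jX,f),\qquad u_\kappa(X)=\kappa(j_X)^{-1},\qquad O^\kappa(X,f)=u_\kappa(X)I^\kappa(X,f).
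\]
Thus $I^\kappa$ has constant coefficients along $\treg$, whereas $O^\kappa$ is based at the Kostant section. We use the $I^\kappa$ to identify $E^{J_\T}$ with $E^{\K(\T)}$.

Let $\e=(\H,s)$ be an endoscopic triple for $\G$ \cite[\S1.1]{KV12}, not necessarily elliptic. Here $s\in Z(\widehat\H)^\Gamma$, and we suppress the embedding $\widehat\H\to\widehat\G$. An admissible isomorphism $\iota:\T_\H\to\T$ between maximal tori of $\H$ and $\G$ carries $s$ to an element $s_\iota\in\widehat\T^\Gamma$. It carries the roots of $\H$ to the roots $\alpha$ with $\alpha^\vee(s_\iota)=1$. Write $\kappa_\iota$ for the class of $s_\iota$ in $\K(\T)$. Conversely, any $\T$ and any element of $\widehat\T^\Gamma$ determine a triple.

For $X\in\treg$, the stable classes in $\h(F)$ above $\chi(X)$ are those of the elements $\iota^{-1}X$, where $\iota$ runs over the admissible isomorphisms onto $\T$ modulo stable conjugacy in $\H$. Let $\nu:\q_\H\to\q$ be the map of adjoint quotients. Give $\h$ the invariant form for which all $\iota$ are isometries \cite[\S VIII.6]{Wal95}. Write $SI(\cdot,g)$ for the normalized stable orbital integrals of $g\in C_c^\infty(\h(F))$, and $\SI(\h)$ for the quotient by the functions for which these vanish.

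We use the following known results.
\begin{enumerate}
\item[(T1)] Each $f\in\II(\g)$ has a unique transfer $f^\e\in\SI(\h)$, characterized by
\[
SI(\iota^{-1}X,f^\e)=O^{\kappa_\iota}(X,f)\quad\text{for all $\iota$ and $X$}.
\]
This combines the transfer theorem \cite{Wal97,Wal06,Ngo10} with \cite[Theorem 5.1]{Kot99}, by which the suitably normalized transfer factor is $1$ on the Kostant section.
\item[(T2)] We have $(af)^\e=(a\circ\nu)f^\e$ and $(\FF f)^\e=c_\e\FF(f^\e)$. The constant $c_\e$ is a ratio of the Weil indices of the quadratic spaces $\g(F)$ and $\h(F)$. See \cite{Wal97} and \cite[Theorem 4.1.3]{KV12}.
\item[(T3)] For $\kappa=\kappa_\iota$ and $X,X'\in\treg$, we have
\[
u_\kappa(X)/u_\kappa(X')=\prod\varepsilon_\alpha\bigl(\alpha(X)/\alpha(X')\bigr),
\]
the product running over the $\Gamma$-orbits of symmetric roots that do not come from $\H$. Indeed, $u_\kappa(X)$ is the transfer factor, and only its term $\Delta_{\mathrm{II}}$ varies with $X$ (see \cite{LS87} and \cite[\S1.2]{KV12}).
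\item[(T4)] Let $\T_\H$ be elliptic in $\H$, let $X\in\t_\H(F)$ be regular, and put $N=\dim\H-\rk\H$. For small $t\in F^\times$, the integral $SI(t^2X,g)$ is a polynomial in $|t|$ of degree at most $N$. The coefficient of $|t|^N$ is $\delta\,D_\h(X)^{1/2}g(0)$, with $\delta\ne0$ independent of $X$ and $g$. This follows from the homogeneity of Shalika germs and the formula for the germ of the zero orbit. On elliptic elements that germ is a nonzero constant, depending only on $\H$, divided by the volume of the centralizer modulo the split center (see \cite[\S\S8--9]{HC99} and \cite{Rog81}).
\end{enumerate}
By (T3), $u_\kappa(t^2X)=u_\kappa(X)$, and $u_\kappa^{-1}$ is a constant multiple of $u_\kappa$.

\subsection{Endoscopic types}\label{types}

\begin{df}
Say that $(\T,\kappa)$ \emph{arises from} $\e$ if $\kappa=\kappa_\iota$ for some admissible $\iota$ onto $\T$. Write $\e'\le\e$ if every pair that arises from $\e'$ arises from $\e$. An \emph{endoscopic type} is an equivalence class for this preorder. Let $\EE$ be the partially ordered set of types.
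\end{df}

View $\kappa\in\K(\T)$ as a coset in $\widehat\T^\Gamma$. Let $R_\kappa$ be the set of roots $\alpha$ such that $\alpha^\vee$ is identically $1$ on this coset, and put
\[
D_\kappa(X)=\prod_{\alpha\in R_\kappa}|\alpha(X)|.
\]
Call $s\in\kappa$ \emph{generic} if $\alpha^\vee(s)\neq1$ for all $\alpha\notin R_\kappa$. Since coroots are trivial on $Z(\widehat\G)$, the generic elements form a dense Zariski open subset of the coset.

\begin{lm}\label{poset}
\begin{enumerate}[(i)]
\item The type $\e(\T,\kappa)$ of the triple attached to a generic $s\in\kappa$ is independent of $s$. The torus $\T$ is elliptic in the group of this triple.
\item The pair $(\T,\kappa)$ arises from $\e$ if and only if $\e(\T,\kappa)\le\e$.
\item Suppose that $\kappa=\kappa_\iota$, with $\iota:\T_\H\to\T$. If $\T_\H$ is elliptic, then $\e(\T,\kappa)$ is the type of $\e$, and $R_\kappa$ is the set of roots of $\H$. Otherwise $R_\kappa$ is a proper subset of that set.
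\end{enumerate}
\end{lm}
\begin{proof}
In the situation of (iii), identify $\T_\H$ with $\T$, and let $\M$ be the centralizer in $\H$ of the split part of $\T$. A coroot $\alpha^\vee$ is trivial on $\widehat\T^{\Gamma,0}$ exactly when its $\Gamma$-orbit sums to zero, that is, when $\alpha$ is trivial on the split part of $\T$. So $R_\kappa$ is the set of roots of $\M$, and $\widehat\T^{\Gamma,0}=Z(\widehat\M)^{\Gamma,0}$.

A generic element of $\kappa$ therefore has the form $sz$, with $z\in Z(\widehat\M)^{\Gamma,0}Z(\widehat\G)^\Gamma$, and its triple is $(\M,sz)$. An admissible isomorphism from a maximal torus of $\M$ onto some $\T_1$ is also admissible for $\H$, and it sends $z$ to the trivial class in $\K(\T_1)$. Hence $(\M,sz)\le\e$, and the two are equivalent if $\M=\H$.

Taking for $\e$ the triple of a generic element, in which case $\M=\H$, gives (i). Parts (ii) and (iii) follow.
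\end{proof}

Every $\H$ has an elliptic maximal torus \cite[Theorem 6.21]{PR94}. So every type has the form $\e(\T,\kappa)$, and $\EE$ is finite. The proof also shows that the types below $\e$ are those supplied by the Levi subgroups of $\H$.

\subsection{A separation hypothesis}\label{separation}

\begin{hyp}\label{sep}
For every maximal torus $\T$, the functions $u_\kappa D_\kappa^{1/2}$, for $\kappa\in\K(\T)$, are linearly independent on $\treg$.
\end{hyp}

Call $\G$ \emph{classical} if it is the quotient of a quasi-split group $\GL_n$, $\mathrm U_n$, $\SO_{2n+1}$, $\Sp_{2n}$ or $\SO_{2n}$ by a central subgroup.

\begin{lm}\label{classical}
Classical groups satisfy Hypothesis \ref{sep}.
\end{lm}
\begin{proof}
Passing to a central quotient replaces $J_\T$ by a quotient, and hence $\K(\T)$ by a subgroup. The functions in question pull back to the corresponding functions for the original group. So we need only treat the five groups listed. We may assume that $\K(\T)\neq1$, which excludes $\GL_n$ and $\SO_2$.

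\emph{Step 1: a description of $\K(\T)$.}
The group $\Gamma$ acts by signed permutations on the standard basis $e_1,\dots,e_n$ of the characters of $\T$. Call a $\Gamma$-orbit $B\subset\{1,\dots,n\}$ a \emph{block} if $-e_i\in\Gamma e_i$ for $i\in B$. An element $s\in\widehat\T^\Gamma\subset(\CC^\times)^n$ has a constant coordinate $s_B=\pm1$ on each block. Each other orbit contributes a factor $\CC^\times$ to $\widehat\T^\Gamma$. For $\Sp_{2n}$, add a formal block $\infty$, of size $1/2$, with $s_\infty=1$.

The group $Z(\widehat\G)^\Gamma$ is trivial for $\Sp_{2n}$ and is $\{\pm1\}$ in the other cases. So $\kappa$ is determined by the equivalence relation $s_B=s_{B'}$ on the blocks, which has at most two classes.

Say that a root \emph{links} distinct blocks $B$ and $B'$ if it has the form $\pm e_i\pm e_{i'}$ with $i\in B$ and $i'\in B'$, or the form $\pm2e_i$ with $i\in B$ and $B'=\infty$. There are $\rho|B||B'|$ such roots, where $\rho=2$ for $\mathrm U_n$ and $\rho=4$ otherwise. They lie in $R_\kappa$ exactly when $B$ and $B'$ are equivalent. For any other root, membership in $R_\kappa$ does not depend on $\kappa$.

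\emph{Step 2: separating the scales.}
Fix $\kappa_0$. Number the blocks $B_1,\dots,B_k$ so that the classes of $\kappa_0$ are $\{B_1,\dots,B_m\}$ and $\{B_{m+1},\dots,B_k\}$, with $0\le m<k$. For $\Sp_{2n}$ we require that $B_k=\infty$. In the other cases we require the total size of the second class to be at least that of the first.

Fix $X\in\treg$ with all $e_i(X)\ne0$. Let $X(t)\in\t(F)$ be obtained by multiplying the coordinates in $B_r$ by $t_r^2$, where $t_r\in F^\times$. Restrict $t$ to the region where $|t_1|$ and all $|t_{r+1}/t_r|$ are small. If a root $\alpha$ involves an index outside the blocks, then $\alpha(X(t))$ is close to a nonzero constant. Otherwise the same is true of $t_r^{-2}\alpha(X(t))$, where $B_r$ is the first block that $\alpha$ involves. So $X(t)$ is regular, $u_\kappa(X(t))$ is constant by (T3), and
\[
(u_\kappa D_\kappa^{1/2})(X(t))=C_\kappa\prod_r|t_r|^{\,d_r+\rho|B_r|\sigma_r(\kappa)}.
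\]
Here $C_\kappa\ne0$, the $d_r$ do not depend on $\kappa$, and $\sigma_r(\kappa)$ is the total size of the blocks after $B_r$ that are equivalent to it. Distinct monomials are linearly independent on our region. To see that $\kappa_0$ occurs in no linear relation, it therefore suffices to show that the numbers $\sigma_r(\kappa_0)$ determine $\kappa_0$.

\emph{Step 3: recovering $\kappa_0$.}
Suppose that $\sigma_r(\kappa)=\sigma_r(\kappa_0)$ for all $r$. Let $1\le r<k$, and assume by descending induction that the two equivalence relations agree on $B_{r+1},\dots,B_k$. These blocks split into the class of $B_k$ and its complement, which may be empty. The two parts have different total sizes. For $\Sp_{2n}$, exactly one of the sizes is an integer. In the other cases, the class of $B_k$ is strictly larger, by our numbering. Hence $\sigma_r$ determines which part $B_r$ joins. This completes the induction, and $\kappa=\kappa_0$.
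\end{proof}

\subsection{The main result}\label{main result}

\begin{df}
A submodule $V\subset\II(\g)\otimes E$ is \emph{diagonal} if each $V_\T\subset E^{\K(\T)}$ is a product of subspaces of $E$.
\end{df}

Let $E_\bullet=(E_\e)_{\e\in\EE}$ be an increasing family of subspaces of $E$. Put
\[
V(E_\bullet)=\{f\in\II(\g)\otimes E\mid I^\kappa(X,f)\in E_{\e(\T,\kappa)}\text{ for all }\T,\ \kappa\text{ and }X\in\treg\}.
\]
By (T1) and Lemma \ref{poset}(ii), this is the set of $f$ such that $f^\e\in\SI(\h)\otimes E_\e$ for every triple $\e$. So it is a submodule, by (T2). Remark \ref{local} gives
\begin{equation}\label{fiber}
V(E_\bullet)_\T=\prod_{\kappa\in\K(\T)}E_{\e(\T,\kappa)}.
\end{equation}

\begin{thm}\label{main}
Let $\G$ be quasi-split.
\begin{enumerate}[(i)]
\item The map $E_\bullet\mapsto V(E_\bullet)$ is an isomorphism of ordered sets from the increasing families of subspaces of $E$ onto the diagonal submodules of $\II(\g)\otimes E$.
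\item If Hypothesis \ref{sep} holds, in particular if $\G$ is classical, then every submodule is diagonal.
\end{enumerate}
\end{thm}
\begin{proof}
Let $V$ be a submodule, and assume either that $V$ is diagonal or that Hypothesis \ref{sep} holds. In view of \eqref{fiber}, it suffices to show that $V$ has the form $V(E_\bullet)$.

Let $E_\e$ be the span of the vectors $I^\kappa(X,f)$, with $f\in V$, $(\T,\kappa)$ arising from $\e$, and $X\in\treg$. This family is increasing, and $V\subset V(E_\bullet)$. Call a tuple $(\lambda_\kappa)_{\kappa\in\K(\T)}$ of linear forms on $E$ a \emph{relation on $\T$} if
\[
\sum_\kappa\lambda_\kappa(I^\kappa(X,f))=0\quad\text{for all $f\in V$.}
\]
By Theorem \ref{constant}(i), this holds for all $X\in\treg$ as soon as it holds for one. We claim that
\begin{equation}\label{claim}
\text{in every relation, each $\lambda_\kappa$ vanishes on $E_{\e(\T,\kappa)}$.}
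\end{equation}
The claim gives $V_\T=V(E_\bullet)_\T$ for all $\T$, and then $V=V(E_\bullet)$ by Theorem \ref{constant}(ii).

If $V$ is diagonal, each component of a relation is a relation, so in that case we need only consider relations with one nonzero component. We prove \eqref{claim} for nonzero relations, on all tori at once, by induction on
\[
N=\max\{|R_\kappa|:\lambda_\kappa\ne0\}.
\]

\emph{Step 1: vanishing at the origin.}
For each $\kappa$ with $\lambda_\kappa\ne0$, let $\e_\kappa$ be the triple of a generic element of $\kappa$, and let $\H_\kappa$ be its group. Regard $\T$ as an elliptic maximal torus of $\H_\kappa$. Let $f\in V$, and let $g_\kappa\in C_c^\infty(\h_\kappa(F))$ be any transfer of $\lambda_\kappa\circ f$. By (T1), the relation reads
\[
\sum_\kappa u_\kappa(X)^{-1}SI(X,g_\kappa)=0\qquad(X\in\treg).
\]
Replace $X$ by $t^2X$ and take the coefficient of $|t|^N$ for small $t$. By (T3) and (T4),
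\[
\sum_{|R_\kappa|=N}\delta_\kappa\,g_\kappa(0)\,u_\kappa(X)D_\kappa(X)^{1/2}=0\qquad(X\in\treg),
\]
with nonzero constants $\delta_\kappa$. Either this sum has one term or Hypothesis \ref{sep} applies. In both cases $g_\kappa(0)=0$ whenever $|R_\kappa|=N$.

\emph{Step 2: relations on all tori.}
Fix such a $\kappa$, and write $\e$, $\H$ and $\lambda$ for $\e_\kappa$, $\H_\kappa$ and $\lambda_\kappa$. Let $f\in V$, and let $g$ be a transfer of $\lambda\circ f$. Apply Step 1 to $\FF(af)\in V$. By (T2), we obtain
\[
\int_{\h(F)}(a\circ\nu)\,g=0\quad\text{for every $a$.}
\]
Let $\T_1$ be any maximal torus of $\G$, let $X_1\in\t_{1,\mathrm{reg}}$, and let $a$ be the characteristic function of a small neighborhood of $\chi(X_1)$. The Weyl integration formula for $\h$ gives
\[
\sum_\iota D_\h(\iota^{-1}X_1)^{1/2}\,SI(\iota^{-1}X_1,g)=0,
\]
where $\iota$ runs over the admissible isomorphisms onto $\T_1$ modulo stable conjugacy. For $\mu\in\K(\T_1)$, put
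\[
w_\mu(X_1)=\sum_{\iota\,:\,\kappa_\iota=\mu}D_\h(\iota^{-1}X_1)^{1/2}.
\]
By (T1), for every $X_1$ the tuple
\begin{equation}\label{new relation}
\bigl(u_\mu(X_1)\,w_\mu(X_1)\,\lambda\bigr)_{\mu\in\K(\T_1)}
\end{equation}
is a relation on $\T_1$. The number $w_\mu(X_1)$ is positive if $(\T_1,\mu)$ arises from $\e$, and is zero otherwise.

\emph{Step 3: splitting the new relations.}
We show that $\lambda(I^\mu(\cdot,f))=0$ for all $f\in V$ whenever $(\T_1,\mu)$ arises from $\e$. If $V$ is diagonal, this is immediate from \eqref{new relation}. So assume Hypothesis \ref{sep}. The tori $\iota^{-1}\T_1$ have the same split rank, so either all or none of them are elliptic in $\H$.

If none is elliptic, then by Lemma \ref{poset}(iii) the relation \eqref{new relation} involves only $\mu$ with $|R_\mu|<N$. The induction hypothesis gives what we want.

If all are elliptic, the same lemma gives $w_\mu=n_\mu D_\mu^{1/2}$, where $n_\mu$ is the number of $\iota$ with $\kappa_\iota=\mu$. Since \eqref{new relation} is a relation, we may evaluate it at any $X_2\in\t_{1,\mathrm{reg}}$:
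\[
\sum_\mu n_\mu\,\lambda(I^\mu(X_2,f))\cdot u_\mu(X_1)D_\mu(X_1)^{1/2}=0.
\]
Fix $X_2$ and $f$, and let $X_1$ vary. Hypothesis \ref{sep} gives $n_\mu\lambda(I^\mu(X_2,f))=0$ for each $\mu$, as required.

We have shown that $\lambda_\kappa$ vanishes on $E_{\e(\T,\kappa)}$ whenever $|R_\kappa|=N$. Removing these components from the original relation leaves a relation that is zero or has smaller $N$. This completes the induction.
\end{proof}

\begin{cor}\label{lattice}
Let $\G$ be classical. The submodules of $\II(\g)$ are the spaces
\[
\{f\mid f^\e=0\text{ for all }\e\in\Sigma\},
\]
one for each downward closed subset $\Sigma\subset\EE$. The module $\II(\g)$ has length $|\EE|$, and its composition factors are pairwise nonisomorphic.
\end{cor}
\begin{proof}
The first assertion is Theorem \ref{main} for $E=\CC$. Along a composition series, $\Sigma$ therefore changes by one element at each step, which gives the length.

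Let $V_1/V_1'$ and $V_2/V_2'$ be the steps attached to two different types. By Theorem \ref{main} for $E=\CC^2$, the only submodules strictly between $V_1'\oplus V_2'$ and $V_1\oplus V_2$ are $V_1\oplus V_2'$ and $V_1'\oplus V_2$. The graph of an isomorphism $V_1/V_1'\to V_2/V_2'$ would give a third.
\end{proof}

For example, when $\G=\SO_5$ there are five types, with groups $\SO_5$, $\SO_3\times\SO_3$, $\GL_1\times\SO_3$, $\GL_2$ and $\GL_1\times\GL_1$. So $\II(\g)$ has length five for every $F$.

Let $\T_0$ be a maximal torus in a Borel $F$-subgroup of $\G$.

\begin{cor}\label{stable}
Let $\G$ be any quasi-split group. The submodules of $\SI(\g)$ are the subspaces defined by the vanishing of stable orbital integrals on some set of Levi subalgebras. An element generates $\SI(\g)$ if and only if its stable orbital integrals do not vanish identically on $\t_{0,\mathrm{reg}}$.
\end{cor}
\begin{proof}
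By Remark \ref{local}, the relations of a submodule containing the kernel of $\II(\g)\to\SI(\g)$ involve only $\kappa=1$. Such a submodule is diagonal. By Theorem \ref{main}(i), these submodules correspond to the downward closed sets of types $\e\le(\G,1)$. Those types are the $(\M,1)$ with $\M$ a Levi subgroup, and each such $\M$ contains a conjugate of $\T_0$.
\end{proof}

\subsection{All pairs of functions with matching orbital integrals}\label{all pairs}
The action map $\G(F)\times(Y+L_F)\to\g(F)$ is submersive at $(1,Y)$. So $Y$ has compact open neighborhoods contained in $\Ad\G(F)(Y+L_F)$. Let $\phi$ be the characteristic function of any one of them. Under the hypotheses of \cite[\S3]{AFV18}, we may take $\phi=\one_{Y+\g_{x,0+}}$, and then $\phi^\e$ is an explicit multiple of $\phi_\H$ \cite[\S\S2.8, 3.7]{AFV18}.

\begin{cor}\label{generation}
Let $\G$ be classical.
\begin{enumerate}[(i)]
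\item The function $\phi$ generates $\II(\g)$. For each triple $\e$, every matching pair in $\II(\g)\times\SI(\h)$ is a finite sum of pairs
\[
\Bigl(a_0\FF a_1\FF\cdots\FF a_k\,\phi,\ \ c_\e^{\,k}\,(a_0\circ\nu)\FF(a_1\circ\nu)\FF\cdots\FF(a_k\circ\nu)\,\phi^\e\Bigr),
\]
with $a_0,\dots,a_k$ locally constant on $\q(F)$.
\item If $\G$ is adjoint, the same holds with $\phi$ replaced by any function having a nonzero orbital integral on $\t_{0,\mathrm{reg}}$. This applies to the characteristic function of any lattice in $\g(F)$.
\end{enumerate}
\end{cor}
\begin{proof}
By Corollary \ref{lattice}, an element generates $\II(\g)$ if and only if none of its transfers is zero.

(i) In each stable class, the support of $\phi$ meets at most the rational class of the Kostant section. Hence
\begin{equation}\label{phi}
O^\kappa(X,\phi)=I(j_XX,\phi)\quad\text{for all $\kappa$.}
\end{equation}
For small $X$, the point of $Y+L_F$ above $\chi(X)$ is close to $Y$, so this number is positive. Thus $\phi$ generates. The assertion about pairs follows from (T2).

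(ii) It suffices to show that $\e(\T_0,1)$ is the only minimal type. A minimal type has the form $\e(\T,\kappa)$ with $R_\kappa=\emptyset$. Choose a generic $s\in\kappa$ in the maximal compact subgroup of $\widehat\T$. Then $s$ is regular in $\widehat\G$. As $\widehat\G$ is simply connected, there is a unique system of positive roots for which $s$ lies in the exponential of the fundamental alcove. Since $\Gamma$ fixes $s$, it preserves this system. So $\T$ lies in a Borel $F$-subgroup, and is conjugate to $\T_0$. Finally, $\T_0$ is an induced torus because $\G$ is adjoint, so $\kappa=1$.
\end{proof}

\subsection{Power maps and exceptional groups}\label{power}
Here $\G$ is again an arbitrary quasi-split group.

\begin{pro}\label{adams}
Let $n$ be an integer prime to the orders of all the groups $\K(\T)$. There is a unique linear automorphism $\Psi^n$ of $\II(\g)$ such that
\[
O^\kappa(X,\Psi^nf)=O^{\kappa^n}(X,f)\quad\text{for all $\T$, $\kappa$ and $X\in\treg$.}
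\]
It commutes with $\FF$ and with the multiplications $f\mapsto af$.
\end{pro}
\begin{proof}
Let $V\subset\II(\g)\oplus\II(\g)$ consist of the pairs $(f,f')$ with $O^\kappa(X,f')=O^{\kappa^n}(X,f)$ for all $\T$, $\kappa$ and $X$.

Each of $\kappa$ and $\kappa^n$ is a power of the other, so $R_\kappa=R_{\kappa^n}$. The $n$th power map of $\widehat\T^{\Gamma,0}$ is surjective, so we can choose $s\in\kappa$ with both $s$ and $s^n$ generic. The triples $\e=(\H,s)$ and $\e^n=(\H,s^n)$ then have the same group and the same admissible isomorphisms, and $c_\e=c_{\e^n}$. By (T1), $V$ is defined by the equations $(f')^\e=f^{\e^n}$ for all triples $\e$ obtained in this way. By (T2), it is a submodule.

Both projections $V\to\II(\g)$ are injective. Their images are submodules $V'$ with $V'_\T=\CC^{J_\T}$ for all $\T$, by Remark \ref{local}. So both are surjective, by Theorem \ref{constant}(ii). Thus $V$ is the graph of the required automorphism.
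\end{proof}

\begin{cor}\label{exceptional}
Suppose that some $\K(\T)$ contains an element of order greater than two. Then $\II(\g)$ has a submodule that is not diagonal, and $\phi$ does not generate $\II(\g)$. This happens for every split simple group of exceptional type.
\end{cor}
\begin{proof}
Let $V$ be the submodule of fixed points of the power map for $n=-1$. By Remark \ref{local}, $V_X$ is defined by the equations $O^\kappa=O^{\kappa^{-1}}$. So $V$ is proper and not diagonal. It contains $\phi$, by \eqref{phi}.

Let $\G$ be split and exceptional. Some simple root of $\widehat\G$ has coefficient $3$ in the highest root. The corresponding vertex of the fundamental alcove gives an element $s$ with semisimple connected centralizer and of order $3$ modulo $Z(\widehat\G)$. Let $\H$ be the associated split endoscopic group, and let $\iota:\T_\H\to\T$ be admissible, with $\T_\H$ elliptic. Then $\widehat\T^\Gamma$ is finite, so $\kappa_\iota$ has order $3$.
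\end{proof}

\begin{thebibliography}{AFV18}

\bibitem[AFV18]{AFV18} J. D. Adler, J. Fintzen, and S. Varma, \emph{On Kostant sections and topological nilpotence}, J. London Math. Soc. (2) \textbf{97} (2018), 325--351.

\bibitem[Art96]{Art96} J. Arthur, \emph{On local character relations}, Selecta Math. (N.S.) \textbf{2} (1996), 501--579.

\bibitem[HC99]{HC99} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S. DeBacker and P. J. Sally, Jr., University Lecture Series 16, Amer. Math. Soc., 1999.

\bibitem[HK84]{HK84} R. Hotta and M. Kashiwara, \emph{The invariant holonomic system on a semisimple Lie algebra}, Invent. Math. \textbf{75} (1984), 327--358.

\bibitem[KP01]{KP01} D. Kazhdan and A. Polishchuk, \emph{Generalization of a theorem of Waldspurger to nice representations}, arXiv:math/0106245.

\bibitem[KV12]{KV12} D. Kazhdan and Y. Varshavsky, \emph{On endoscopic transfer of Deligne--Lusztig functions}, Duke Math. J. \textbf{161} (2012), 675--732.

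\bibitem[Kot86]{Kot86} R. E. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986), 365--399.

\bibitem[Kot99]{Kot99} R. E. Kottwitz, \emph{Transfer factors for Lie algebras}, Represent. Theory \textbf{3} (1999), 127--138.

\bibitem[LS87]{LS87} R. P. Langlands and D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. \textbf{278} (1987), 219--271.

\bibitem[LeS97]{LeS97} T. Levasseur and J. T. Stafford, \emph{Semi-simplicity of invariant holonomic systems on a reductive Lie algebra}, Amer. J. Math. \textbf{119} (1997), 1095--1117.

\bibitem[Ng\^o10]{Ngo10} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{111} (2010), 1--169.

\bibitem[PR94]{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Rog81]{Rog81} J. D. Rogawski, \emph{An application of the building to orbital integrals}, Compositio Math. \textbf{42} (1981), 417--423.

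\bibitem[Wal95]{Wal95} J.-L. Waldspurger, \emph{Une formule des traces locale pour les alg\`ebres de Lie $p$-adiques}, J. Reine Angew. Math. \textbf{465} (1995), 41--99.

\bibitem[Wal97]{Wal97} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. \textbf{105} (1997), 153--236.

\bibitem[Wal06]{Wal06} J.-L. Waldspurger, \emph{Endoscopie et changement de caract\'eristique}, J. Inst. Math. Jussieu \textbf{5} (2006), 423--525.

\bibitem[Wal14]{Wal14} J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue I: endoscopie tordue sur un corps local}, arXiv:1401.4569.

\bibitem[Wll93]{Wll93} N. R. Wallach, \emph{Invariant differential operators on a reductive Lie algebra and Weyl group representations}, J. Amer. Math. Soc. \textbf{6} (1993), 779--816.

\bibitem[Wei64]{Wei64} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

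\end{thebibliography}
\end{document}
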